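\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F_2}
\newcommand{\E}{\mathbb E}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\MM}{\mathsf M}
\newcommand{\ff}{\mathfrak f}
\newcommand{\Nm}{\mathbf N}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Higher Selmer Groups of Quadratic Twists]{Higher Selmer Groups of Quadratic Twists of Abelian Varieties with Rational Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be any abelian variety over a number field $K$ with $A[2^{k+1}]\subset A(K)$. We determine the distribution of the $2^k$-Selmer groups of the quadratic twists of $A$, and show that a group which occurs for one nontrivial twist occurs with positive density. We also determine the distribution of the $2^k$-torsion in the principal genus of a quadratic extension of $K$ whenever $\mu_{2^{k+1}}\subset K$. Both situations are excluded from Smith's theorems. The only symbols whose equidistribution enters the proof are quadratic residue symbols.
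\end{abstract}

\maketitle

\section{Introduction}

\subsection{Distributions of Higher Selmer Groups}

Let $A$ be an abelian variety over a number field $K$ and let $A^\chi$ be its twist by a quadratic character $\chi$. For $k\ge1$, put
$$S_k(A^\chi)=\Sel_{2^\infty}(A^\chi/K)[2^k].$$
This is the $2^k$-Selmer group of $A^\chi$ modulo the image of the rational torsion. For an elliptic curve, the dimension of $S_1$ is the \textbf{2-Selmer rank}. We order characters by the norm of the conductor, and ask which groups occur as $S_k(A^\chi)$ and how often.

A conjecture in work of Mazur and Rubin \cite{MR} predicted that every 2-Selmer rank permitted by parity is taken by a positive proportion of the twists of an elliptic curve. Klagsbrun \cite{K} disproved it by finding curves all of whose twists have 2-Selmer rank at least $r_2$, the number of complex places of $K$. His examples show that when the Galois action on the 4-torsion is small, the twists can remember the local conditions at $2$, so that the universal laws of \cite{PR} and \cite{BKLPR} cannot apply.

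When the Galois action is large enough, the universal laws do hold. For $k=1$ see \cite{HB}, \cite{SD}, \cite{Kane} and \cite{KMR}, and for all $k$ see the work of Smith \cite{S1}, \cite{S2}. Smith's theorem \cite[Theorem 2.14]{S2} requires, among other things, that no nontrivial automorphism of $A[2]$ commute with the connecting maps of $0\to A[2]\to A[4]\to A[2]\to0$. Outside the range of that theorem, he has found the distributions of 2-Selmer ranks and of $2^\infty$-Selmer coranks for elliptic curves over $\Q$ \cite{S3}, and 2-Selmer distributions for certain abelian varieties with extra endomorphisms are found in \cite{BFM}.

We treat the opposite extreme, in which the Galois action is trivial and every connecting map vanishes. Put $R=\Z/2^k$. In Section \ref{bg} we attach to a finite place $v$ and a local character $\chi_v$ a free symplectic $R$-module $V_v$. When $\chi_v=1$ it is $K_v^\times/(K_v^\times)^{2^k}$ with the Hilbert symbol. The points of $A^{\chi_v}(K_v)$ give a submodule $L_v\subset V_v\otimes A[2^k]$.

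The model is as follows. For a finite set $\Sigma$ of finite places, choose the $\chi_v$ with $v\in\Sigma$ independently, with probability inversely proportional to the norm of the conductor. Put $V=\bigoplus_{v\in\Sigma}V_v$ and $L=\bigoplus_{v\in\Sigma}L_v$. Then choose uniformly a \textbf{Lagrangian} $W\subset V$, meaning a free isotropic submodule of half the rank.

\begin{thm}\label{main}
Let $A/K$ be an abelian variety with $A[2^{k+1}]\subset A(K)$ and let $B$ be a finite abelian group. The characters $\chi$ with $S_k(A^\chi)\simeq B$ have a natural density, equal to
$$\lim_{\Sigma}\ \Prob\big(L\cap(W\otimes A[2^k])\simeq B\big),$$
where $\Sigma$ increases to the set of all finite places. The density is positive if $S_k(A^\chi)\simeq B$ for a single $\chi\ne1$. Both statements remain true when $\chi_v$ is prescribed at finitely many places.
\end{thm}

There is no condition on the dimension, endomorphisms, polarizations or reduction of $A$. The theorem therefore applies to every abelian variety and every $k$ over all sufficiently large number fields.

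In two cases the law can be described without reference to $L$. Let $I$ be a free isotropic submodule of rank $m$ in a symplectic module of rank $2(m+u)$. As $m\to\infty$, the law of $W\cap I$ converges to a law $\lambda_u$ on finite $R$-modules, with $\lambda_u(0)=\prod_{i>u}(1+2^{-i})^{-1}$ (Lemma \ref{lambda}).

\begin{thm}\label{tate}
Let $E/K$ be an elliptic curve with $E[2^{k+1}]\subset E(K)$. Suppose that $E$ has multiplicative reduction at each $v\mid2$, and that the subgroup $\mu_{2^k}\subset E[2^k]$ given by the Tate uniformization is the same at all of these places. Consider the $\chi$ that are nontrivial at the odd places of bad reduction and trivial at exactly $s$ places above $2$, and put $u=r_2+s$. In this family, $S_k(E^\chi)$ is distributed as
$$(\Z/2^k)^u\oplus B\oplus B,\qquad B\sim\lambda_u.$$
\end{thm}

The first summand is Klagsbrun's obstruction at level $2^k$. For $k=1$, the curves in \cite{K} satisfy the hypotheses over any field containing their 4-torsion. For any $k$, one gets examples from the points of $X(2^{k+1})$ at which a function whose only pole is one cusp equals $2^{-N}$, with $N$ large.

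\begin{thm}\label{class}
Suppose $\mu_{2^{k+1}}\subset K$. As $F$ runs over the quadratic extensions of $K$, with $\Gal(F/K)=\langle\sigma\rangle$, the $2^k$-torsion of $(1-\sigma)\Cl(F)$ is distributed according to $\lambda_{r_2}$.
\end{thm}

Smith proved Gerth's form \cite{Ge} of the Cohen--Lenstra heuristics for this group when $\mu_4\not\subset K$ \cite[Theorem 1.12]{S1}. That roots of unity alter such heuristics was observed by Malle \cite{Ma}.

All three theorems follow from the equidistribution of a single Lagrangian attached to $\chi$ (Theorem \ref{equi}). We vary many prime factors of the conductor of $\chi$, and use Smith's insight that Selmer data modulo $2^k$ depend on these primes like a polynomial of bounded degree. Smith controls the top-degree terms by means of governing fields. We leave all of the higher terms unknown. We switch the quadratic residue symbols of many disjoint pairs of primes, show that reciprocity makes the effect linear modulo $4$, and deduce that no choice of the higher terms can prevent equidistribution modulo $2^k$.

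These results stop at level $2^k$. Over a fixed field we do not determine the law of the whole $2^\infty$-Selmer group, nor do we treat the Galois actions that lie between ours and Smith's.

\section{Selmer Groups}\label{bg}

From now on we assume $\mu_{2^{k+1}}\subset K$ and identify this group with $\Z/2^{k+1}$. The assumption holds in Theorem \ref{main}, by the Weil pairing attached to a polarization that is not divisible by $2$. The field $K$ is totally imaginary, and ``place'' will mean finite place. We identify $K^\times/(K^\times)^2$ with $\mathrm{Hom}(G_K,\F)$ and write $(\,,)_v\in\F$ for the quadratic Hilbert symbol, which is alternating.

Let $\chi\neq1$ correspond to $d\in K^\times/(K^\times)^2$. The function $\varepsilon=(1-\chi)/2$ is a cocycle for $\Z(\chi)$, and the coboundaries for $R(\chi)$ are the elements of $2R\varepsilon$. Let $Z_v$ be the module of cocycles $G_{K_v}\to R(\chi)$ that lift to cocycles with values in $(\Z/2^{k+1})(\chi)$, and define
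$$V_v=Z_v/R\varepsilon .$$
Put $m_v=[K_v:\Q_2]$ if $v\mid2$ and $m_v=0$ otherwise.

\begin{lemma}\label{local}
The modules $Z_v$ and $V_v$ are free. The rank of $V_v$ is $m_v+2$ if $\chi_v=1$ and $m_v$ otherwise. Cup product gives a perfect alternating pairing on $V_v$. Reduction modulo $2$ identifies $Z_v/2Z_v$ with $\{\gamma:(\gamma,d)_v=0\}$.
\end{lemma}

\begin{proof}
If $\chi_v=1$, the statements about modules follow from Kummer theory. Otherwise, let $\tilde Z$ be the group of cocycles with values in $(\Z/2^{k+1})(\chi)$. For $1\le j\le k+1$, the groups $H^0$ and $H^2$ of $(\Z/2^j)(\chi)$ have order $2$, so the local Euler characteristic formula gives $|\tilde Z[2^j]|=2^{j(m_v+1)+1}$. Hence $\tilde Z\simeq(\Z/2^{k+1})^{m_v+1}\oplus\Z/2$, and $Z_v\simeq2\tilde Z$ is free of rank $m_v+1$. Since $\varepsilon$ is nonzero modulo $2$, $V_v$ is free. The reduction of $Z_v$ has dimension $m_v+1$. Its elements lift to $(\Z/4)(\chi)$, and the obstruction to such a lift is $(\gamma,\gamma)_v+(\gamma,d)_v=(\gamma,d)_v$. Comparing dimensions gives the last claim.

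In all cases, the image of $R\varepsilon$ in $H^1(K_v,R(\chi))$ is the kernel of the map to $H^1(K_v,(\Z/2^{k+1})(\chi))$. By local duality its annihilator is the image of $Z_v$, so the pairing is perfect. The self-pairing of a lift is killed by $2$ in $\Z/2^{k+1}$, and so vanishes in $R$.
\end{proof}

In particular $Z_v=R\varepsilon$ when $v\nmid2$ and $\chi_v\ne1$.

Let $\Sigma$ be a finite set of places, containing those above $2$, such that the ring $\mathcal O_\Sigma$ of $\Sigma$-integers has odd class number. Put $V=\bigoplus_{v\in\Sigma}V_v$. Its rank is $2n$, where
\begin{equation}\label{rank}
n=r_2+\#\{v\in\Sigma:\chi_v=1\}.
\end{equation}
Consider the cocycles $G_K\to R(\chi)$ that lie in $Z_v$ at every place and are unramified at each $v\notin\Sigma$ with $\chi_v=1$. Let $H(\chi)$ be their quotient by $R\varepsilon$, and let $W_\chi$ be the image of $\loc:H(\chi)\to V$. Let $\overline H(\chi)$ be the group defined in the same way with $k=1$. By Lemma \ref{local}, $\gamma\mapsto2^{k-1}\gamma$ identifies $\overline H(\chi)\to V/2V$ with $H(\chi)[2]\to V[2]$.

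\begin{lemma}\label{lag}
We have $W_\chi=W_\chi^\perp$. The map $\loc$ is injective if and only if $\overline H(\chi)\to V/2V$ is, and in that case $W_\chi$ is a Lagrangian.
\end{lemma}

\begin{proof}
The conditions outside $\Sigma$ are self-dual, so the first claim is Poitou--Tate duality. Injectivity can be checked on $2$-torsion. If it holds, then $\dim W_\chi[2]=n$ by the first claim with $k=1$. Since $|W_\chi|=|R|^n$, the module $W_\chi$ is free.
\end{proof}

\begin{proposition}\label{selmer}
Suppose $A[2^{k+1}]\subset A(K)$ and that $\Sigma$ contains the places of bad reduction. The cocycles representing the Kummer image of $A^\chi(K_v)$ form the preimage in $Z_v\otimes A[2^k]$ of a submodule $L_v\subset V_v\otimes A[2^k]$. If $\loc$ is injective, then
$$S_k(A^\chi)\simeq L\cap(W_\chi\otimes A[2^k]).$$
\end{proposition}

\begin{proof}
We have $A^\chi[2^k]=R(\chi)\otimes A[2^k]$. Kummer cocycles lift to $A^\chi[2^{k+1}]$, so they lie in $Z_v\otimes A[2^k]$. Those coming from $A[2]$ make up $\varepsilon\otimes A[2^k]$. This proves the first claim, and shows that the Kummer conditions outside $\Sigma$ are the ones defining $H(\chi)\otimes A[2^k]$. Finally $A^\chi(K)[2^\infty]=A[2]$, so $S_k(A^\chi)$ is the group of Selmer cocycles modulo $\varepsilon\otimes A[2^k]$.
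\end{proof}

Fix the characters $\chi_v$ for $v\in\Sigma$, and hence $V$. Write $D$ for the set of primes outside $\Sigma$ at which $\chi$ ramifies. Let $\mathcal F(X)$ be the set of $\chi$ with the given local components and $\prod_{p\in D}\Nm p\le X$. The following is our central result.

\begin{theorem}\label{equi}
As $X\to\infty$, the proportion of $\chi\in\mathcal F(X)$ for which $\loc$ is injective tends to $\prod_{i>n}(1+2^{-i})^{-1}$. Among these $\chi$, the module $W_\chi$ is equidistributed over the Lagrangians of $V$.
\end{theorem}

We use one result of Smith, which concerns only $k=1$.

\begin{theorem}[Smith]\label{smith}
The average order of $\ker(\overline H(\chi)\to V/2V)$ over $\mathcal F(X)$ is bounded as $X\to\infty$.
\end{theorem}

\begin{proof}
By \cite[Theorem 2.6]{S2}, the order of the 2-Selmer group of a twist of a divisible Galois module, divided by the largest Tamagawa ratio, has bounded average. Apply this to $\Q_2/\Z_2$, whose Tamagawa ratios are all $1$. The classes in our kernel lie in the Selmer group, since they are unramified outside $\Sigma\cup D$ and die in $H^1(K_v,(\Q_2/\Z_2)(\chi))$ for $v\in\Sigma\cup D$.
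\end{proof}

\begin{lemma}\label{lambda}
The limit $\lambda_u$ exists, and $\lambda_u(0)=\prod_{i>u}(1+2^{-i})^{-1}$.
\end{lemma}

\begin{proof}
Let $I_0$ be a free isotropic submodule of rank $j$ in a symplectic module of rank $2n$. Given that $W\cap I_0=0$, the module $W\cap I_0^\perp$ maps isomorphically to a Lagrangian $W'$ of $I_0^\perp/I_0$, which is uniform by symmetry. For $j=1$ the condition has probability $(1+2^{-n})^{-1}$, and so in general it has probability $\prod_{n-j<i\le n}(1+2^{-i})^{-1}$. If it holds and $I_0\subset I$, then $W\cap I\simeq W'\cap(I/I_0)$. The laws in ranks $m<m'$ are therefore within $2^{-m-u}$ in total variation. Taking $I_0=I$ gives $\lambda_u(0)$.
\end{proof}

\section{Switching Symbols}\label{switch}

This section contains no arithmetic. Its goal is Proposition \ref{cancel}, for which we need some definitions.

Let $P_1,\dots,P_t$ be finite sets, and choose $p=(p_1,\dots,p_t)$ uniformly from their product. For $I\subset[t]=\{1,\dots,t\}$ write $p_I=(p_a)_{a\in I}$. Suppose we are given \textbf{symbols} $e_{ab}=e_{ba}:P_a\times P_b\to\F$ for $a\ne b$. A sequence of such data is \textbf{quasirandom} if
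$$\sup_{|f|,|g|\le1}\big|\E\, f(p_a)g(p_b)(-1)^{e_{ab}}\big|\to0\qquad\text{for all }a\neq b.$$

Consider a square matrix over $R$, depending on $p$, of the form
$$\MM=\begin{pmatrix}M&B\\B'&B''\end{pmatrix}.$$
The rows and columns of $M$ are indexed by $[t]$ together with finitely many \textbf{fixed} indices, and $B''$ has size $n\times n$. Let $v_{ab}$ be the sum of the basis vectors with indices $a$ and $b$. We call $\MM$ \textbf{graded} if the following hold.
\begin{enumerate}
\item[(G1)] Modulo $2$, $\MM$ is a constant matrix plus $\sum_{a<b}e_{ab}v_{ab}v_{ab}^T$.
\item[(G2)] The $(r,c)$ entry of $\MM$ has the form
\begin{equation}\label{expansion}
\sum_{\{r,c\}\cap[t]\,\subset\, I\,\subset\,[t]}2^{|I\setminus\{r,c\}|}f_{r,c,I}(p_I),
\end{equation}
except that when $r=c=a\in[t]$ we may add any function of $(e_{ab})_{b\ne a}$.
\end{enumerate}
When $M$ is invertible, put
$$G=M^{-1},\qquad U=-GB,\qquad U'=-B'G,\qquad Y=B''-B'GB.$$

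Let $Y^\flat$ be the upper left $n_0\times n_0$ block of $Y$, and let $\psi$ be a nontrivial character of the additive group of symmetric $n_0\times n_0$ matrices over $R$. This group is generated by the matrices $uu^T$, so we may fix $u\in R^{n_0}$ such that $\psi(uu^T)$ has the same order as $\psi$. Suppose $n\ge n_0+N$. For $i\le N$, let $u_i\in R^n$ be $u$ followed by the $i$th basis vector of $R^{n-n_0}$.

A \textbf{block} is a list of $N$ disjoint pairs $\{a_i,b_i\}\subset[t]$. It is \textbf{good} at $p$ if $M$ is invertible and, modulo $2$:
\begin{itemize}
\item $G_{rc}=0$ whenever $r$ and $c$ both belong to the block;
\item row $a_i$ of $U$ is $u_i^T$, and column $a_i$ of $U'$ is $u_i$;
\item row $b_i$ of $U$ and column $b_i$ of $U'$ vanish.
\end{itemize}

\begin{proposition}\label{cancel}
For each $\eta>0$ there is an $N=N(k,\eta)$ with the following property. Take a quasirandom sequence of graded matrices of one fixed shape, such that $Y$ is symmetric whenever $M$ is invertible. Then, for any block,
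$$\limsup\Big(\big|\E\,[1_{\rm good}\,\psi(Y^\flat)]\big|-\eta\,\Prob({\rm good})\Big)\le0.$$
\end{proposition}

We first prove a lemma about polynomials. For $\omega\in\{0,1\}^N$ write $\omega^S=\prod_{i\in S}\omega_i$. The relation between repeated derivatives and multiplication by $2$ used below is familiar from the non-classical polynomials of Tao and Ziegler \cite{TZ}.

\begin{lemma}\label{poly}
Let $Q(\omega)=\sum_Sc_S\omega^S$ with $c_S\in\Z/2^j$. Suppose that $c_S$ is odd when $|S|=1$, and is divisible by both $4$ and $2^{|S|-1}$ when $|S|\ge2$. If $N$ is large in terms of $j$ and $\eta$, then $|\E_\omega\exp(2\pi iQ(\omega)/2^j)|\le\eta$.
\end{lemma}

\begin{proof}
The mean vanishes if $j=1$, so let $j\ge2$. Regard $Q$ as a function on $\F^N$ and put $\partial_hQ(\omega)=Q(\omega+h)-Q(\omega)$. Then $\partial_h^2=-2\partial_h$ and $\partial_{h+h'}=\partial_h+\partial_{h'}+\partial_h\partial_{h'}$. A product of $j+1$ coordinate derivatives involving $s$ distinct coordinates is $\pm2^{j+1-s}$ times the product of those $s$ derivatives, so it kills $Q$. Hence all derivatives of order $j+1$ vanish, and
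$$\partial_{h_1}\cdots\partial_{h_j}Q=2^{j-1}T(h_1,\dots,h_j)$$
for a multilinear form $T$ over $\F$.

Suppose the conclusion fails. Applying Cauchy--Schwarz $j$ times gives $\E(-1)^T\ge\eta^{2^j}$. A multilinear form whose bias is bounded below has bounded partition rank \cite{Mi}. That is, $T=\sum_{l\le r}T_lT_l'$ with $r$ bounded in terms of $j$ and $\eta$, where $T_l$ and $T_l'$ are multilinear in complementary nonempty sets of the variables. Name the factors so that $T_l$ does not involve $h_j$. If $N>rj$, the Chevalley--Warning theorem gives $h\ne0$ with $T_l(h,\dots,h)=0$ for all $l$. Thus $T(h,\dots,h,h')=0$ for all $h'$.

On the other hand, $Q$ is affine modulo $4$ with odd linear coefficients, so
$$\partial_h^{j-1}\partial_{h'}Q=(-2)^{j-2}\partial_h\partial_{h'}Q=2^{j-1}\,h\cdot h'.$$
This forces $h=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cancel}]
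Choose $N$ so that Lemma \ref{poly} applies for all $j\le k$. We may pass to subsequences. In particular, we may suppose that the constant matrix in (G1) and the added diagonal functions in (G2) do not change along the sequence.

\emph{Step 1: making the symbols into independent switches.}
Let $\Phi_I(p_I)$ be the list of all values $f_{r,c,I}(p_I)$, together with $e_{ab}$ when $I=\{a,b\}$. It takes values in a fixed finite set. Draw independent copies $p^1,p^2,\dots$ of $p$. To distinct $i_1,\dots,i_s$ attach the values $\Phi_I(p^{i_1}_{a_1},\dots,p^{i_s}_{a_s})$ for all $I=\{a_1<\dots<a_s\}$. This is an exchangeable array, and along a subsequence it converges in law.

The Aldous--Hoover theorem \cite[Theorem 7.22]{Kal} represents the entry at $(i_1,\dots,i_s)$ of an exchangeable array as a measurable function of independent uniform variables $\xi_J$, $J\subset\{i_1,\dots,i_s\}$. Apply it to the limit, and use the $a$th copy for the $a$th coordinate. We find that the limit law of $\MM$ is given by (G2), with each $\Phi_I$ now a function of $(\xi_J)_{J\subset I}$. Condition (G1) and the symmetry of $Y$ hold almost surely, because any configuration of positive probability occurs in the sequence. It suffices to bound the expectation in this limit.

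By quasirandomness, the product of the four signs $(-1)^{e_{ab}}$ formed from two independent choices of $p_a$ and two of $p_b$ has mean tending to $0$. The limit of this mean is the average over $\xi_\emptyset$ of the fourth power of the box norm of $\E[(-1)^{e_{ab}}\mid\xi_\emptyset,\xi_a,\xi_b]$. So this conditional expectation vanishes.

We may therefore sample as follows. First choose all $\xi_J$ other than the $\xi_{\{a_i,b_i\}}$. Next, independently for each $i$, choose two candidates for $\xi_{\{a_i,b_i\}}$, conditioned on $e_{a_ib_i}=0$ and on $e_{a_ib_i}=1$ respectively. Finally select between them with independent fair bits $\omega_i$. Condition on everything but $\omega$, and write
$$\MM(\omega)=\MM(0)+\Delta,\qquad \Delta=\sum_{S\ne\emptyset}\Delta_S\,\omega^S.$$
Let $[S]$ be the union of the pairs $\{a_i,b_i\}$ with $i\in S$. The value $\Phi_I$ depends on $\omega_i$ only if $I\supset\{a_i,b_i\}$. The added function in entry $(a,a)$ depends on $\omega_i$ only if $a\in\{a_i,b_i\}$. So (G2) gives
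\begin{equation}\label{decay}
\mathrm{ord}_2\,(\Delta_S)_{rc}\ \ge\ 2|S|-1_{r\in[S]}-1_{c\in[S]}.
\end{equation}

\emph{Step 2: expanding $Y$.}
Modulo $2$ we have $\Delta=\sum_i\omega_iv_{a_ib_i}v_{a_ib_i}^T$. Suppose the block is good at $\omega=0$, and let $G,U,U'$ be the values there. Extend $G$ by zeros, and $U$ and $U'$ by the $n\times n$ identity matrix, to all the indices of $\MM$. Then $\Delta G\Delta\equiv0\pmod2$. It follows that $M(\omega)$ is invertible, and that modulo $2$ the three matrices become $G-G\Delta G$, $U-G\Delta U$ and $U'-U'\Delta G$. So the block is good at every $\omega$. The same argument applies from any base point, so goodness does not depend on $\omega$.

Assume that the block is good. We have the finite expansion
$$Y(\omega)=Y(0)+\sum_{\ell\ge1}(-1)^{\ell-1}U'\Delta(G\Delta)^{\ell-1}U .$$
The coefficient $Y_S$ of $\omega^S$ is thus a sum of terms
\begin{equation}\label{chain}
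\pm\big[(\Delta_{S_1})_{r_1c_1}G_{c_1r_2}(\Delta_{S_2})_{r_2c_2}\cdots(\Delta_{S_\ell})_{r_\ell c_\ell}\big]\ U'_{\bullet r_1}U_{c_\ell\bullet},
\end{equation}
with $S_1\cup\dots\cup S_\ell=S$. Goodness gives $\mathrm{ord}_2\,G_{c_jr_{j+1}}\ge1_{c_j\in[S_j]}+1_{r_{j+1}\in[S_{j+1}]}-1$. Put $\sigma=\sum|S_j|$. By (\ref{decay}), the scalar in brackets has valuation at least
$$2\sigma-(\ell-1)-1_{r_1\in[S_1]}-1_{c_\ell\in[S_\ell]}\ \ge\ \sigma-1 .$$
Hence $Y_S\equiv0\pmod{2^{|S|-1}}$, and $Y_{\{i\}}\equiv u_iu_i^T\pmod2$.

Now let $S=\{i,j\}$ and $k\ge2$. A term (\ref{chain}) can be nonzero modulo $4$ only if $\sigma=\ell=2$, $r_1\in[S_1]$ and $c_2\in[S_2]$. Its bracket is even, and goodness determines the two outer factors modulo $2$. Therefore
$$Y_{\{i,j\}}\equiv2g\,u_iu_j^T+2g'\,u_ju_i^T\pmod 4$$
for some $g,g'\in\F$. This matrix is symmetric, since every $Y(\omega)$ is. Comparing the entries $(n_0+i,n_0+j)$ and $(n_0+j,n_0+i)$ gives $g=g'$. So $Y_{\{i,j\}}^\flat\equiv2(g+g')uu^T\equiv0\pmod4$.

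Lemma \ref{poly} now applies to $\psi(Y^\flat(\omega))$, and bounds its mean over $\omega$ by $\eta$. Averaging over the remaining variables completes the proof.
\end{proof}

\section{Local Conditions Modulo 2}\label{modtwo}

The goal of this section is Proposition \ref{markov}, which will show that good blocks are plentiful. We keep $\Sigma$ and $(\chi_v)_{v\in\Sigma}$ fixed. We begin by describing how to sample from $\mathcal F(X)$.

Put $K_\Sigma=K(\sqrt{\mathcal O_\Sigma^\times})$. For a squarefree ideal $\ff$ prime to $\Sigma$, let $\pi_\ff$ generate an odd power of $\ff$ in $\mathcal O_\Sigma$. If a prime $p$ splits completely in $K_\Sigma$, then by class field theory we may and do choose $\pi_p$ to be a square at all places of $\Sigma$. For such $p$, reciprocity gives $(\pi_\ff/p)=(\pi_p/\ff)$.

Class field theory also identifies $\mathcal F(X)$ with the set of squarefree ideals of norm at most $X$, prime to $\Sigma$, that have a certain Artin symbol in $\Gal(K_\Sigma/K)$. By the usual count of ideals in ray classes, $|\mathcal F(X)|\sim cX$ with $c$ independent of the $\chi_v$. The proportion divisible by $\ff$ is always $O(1/\Nm\ff)$, and is $(1+o(1))\prod_{p\mid\ff}(\Nm p+1)^{-1}$ when $\Nm\ff=X^{o(1)}$.

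Fix $t$ and put $\theta_a=\frac13+\frac a{6t}$. For $a\in[t]$, let $\mathcal P_a$ be the set of primes that split completely in $K_\Sigma$ and satisfy
$$(\log X)^{\theta_{a-1}}<\log\Nm p\le(\log X)^{\theta_a}.$$
Cut $\mathcal P_a$ into \textbf{intervals} $P_a$, defined by $y_a<\Nm p\le(1+\delta)y_a$ with $\delta\asymp1/\log X$. Each has $\gg y_a(\log X)^{-2}$ elements.

\begin{lemma}\label{sample}
Up to $o(1)$ in total variation, a uniform $\chi\in\mathcal F(X)$ can be sampled as follows. Choose intervals $P_1,\dots,P_t$ from a suitable distribution. Choose $\chi_0\in\mathcal F(X/y_1\cdots y_t)$ and $p_a\in P_a$ independently and uniformly, and multiply $\chi_0$ by the characters of $\pi_{p_1},\dots,\pi_{p_t}$. If we multiply by the character of $\pi_{p_1}$ alone, the result is within $o(1)$ of a mixture of uniform laws on sets $\mathcal F(X')$ with $X'\ge\sqrt X$.
\end{lemma}

\begin{proof}
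Let $w_a=|D\cap\mathcal P_a|/\sum_{p\in\mathcal P_a}\Nm p^{-1}$. The denominator tends to infinity, so the counts above and Tur\'an's second moment argument show that $w_a\to1$ in probability. They also give $\E\prod w_a\to1$, so $\prod w_a\to1$ in $L^1$. We may thus choose uniformly among all factorizations $(\chi_0,p_1,\dots,p_t)$ of elements of $\mathcal F(X)$. Dropping coprimality, and replacing $\Nm p_a$ by $y_a$ in the size constraint, changes this set by a proportion $o(1)$. For the last claim, condition on $p_2,\dots,p_t$ and use $w_1\to1$ again.
\end{proof}

\begin{lemma}\label{bilinear}
There is a $\delta_0>0$ such that, for coefficients bounded by $1$,
$$\sum_{\Nm\ff\le x}\ \sum_{\Nm p\le y}a_\ff b_p\Big(\frac{\pi_\ff}{p}\Big)\ll xy\min(x,y)^{-\delta_0}.$$
Here $\ff$ is squarefree and prime to $\Sigma$, and $p$ splits completely in $K_\Sigma$.
\end{lemma}

\begin{proof}
This is standard. A nonprincipal ray class character of modulus $\mathfrak m$ has sum $O(\Nm\mathfrak m^{O(1)}z^{1-1/[K:\Q]})$ over the ideals of norm at most $z$. If $x\ge y^C$ with $C$ a large integer, apply Cauchy--Schwarz in $\ff$ and use this bound for the characters $(\pi_p\pi_{p'}/\cdot)$. This saves $y^{-1/2}$. If $x<y^C$, apply H\"older's inequality in $\ff$ with exponent $r=C^2$. This replaces $p$ by a product $\mathfrak n$ of $r$ primes, with bounded coefficients, in a range of length $y^r>x^C$. Cauchy--Schwarz in $\mathfrak n$, with the characters $(\pi_\ff\pi_{\ff'}/\cdot)$, then saves $x^{-1/(2r)}$ in the original sum.
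\end{proof}

Let $D_0$ be the set of primes outside $\Sigma$ at which $\chi_0$ ramifies. Define $e_{ap},e_{ab}\in\F$ by
$$(-1)^{e_{ap}}=(\pi_{p_a}/p)\quad(p\in D_0),\qquad(-1)^{e_{ab}}=(\pi_{p_a}/p_b).$$

\begin{lemma}\label{typical}
With probability $1-o(1)$, the character $\chi_0$ has the following properties. The set $D_0$ has at most $2\log\log X$ elements, avoids the $P_a$, and contains at least two primes with each Frobenius in $\Gal(K_\Sigma/K)$. For each $a$, the vector $(e_{ap})_{p\in D_0}$ takes every value with probability $(1+o(1))2^{-|D_0|}$.
\end{lemma}

\begin{proof}
The claims about $D_0$ are standard. Call $\ff\ne1$ bad if the mean of $(\pi_\ff/p)$ over $P_a$ exceeds $(\log X)^{-3}$ in absolute value. For any fixed $C$ and large $X$, the Siegel--Walfisz theorem over $K$ \cite{Go} shows that no $\ff$ of norm at most $(\log X)^C$ is bad. By Lemma \ref{bilinear}, there are $\ll(\log X)^5x\min(x,y_a)^{-\delta_0}$ bad ideals of norm at most $x$. Taking $C$ large, the sum of $1/\Nm\ff$ over the bad ideals of norm at most $X$ is $o(1)$. So with probability $1-o(1)$, no product of primes in $D_0$ is bad. As $2^{|D_0|}\le(\log X)^2$, Fourier inversion finishes the proof.
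\end{proof}

Assume from now on that $\chi_0$ has these properties. A \textbf{cell} is obtained by fixing the intervals, $\chi_0$, and all $e_{ap}$ with $p\in D_0$. It is a product of subsets of the $P_a$, each of density $\gg(\log X)^{-2}$. By Lemma \ref{bilinear}, the symbols $e_{ab}$ are quasirandom along any sequence of cells with $X\to\infty$. In particular, given $\chi_0$, the bits $e_{ap}$ and $e_{ab}$ are jointly uniform up to $o(1)$ in total variation.

Fix $p_0\in D_0$ and put $D'=D\setminus\{p_0\}$. Let $\mathcal S(\chi)$ be the space of $\gamma\in K^\times/(K^\times)^2$ that are unramified outside $\Sigma\cup D'$ and satisfy $(\gamma,d)_v=0$ for $v\in\Sigma$. At $p\in D'$ we have symplectic coordinates
$$x_p(\gamma)=\mathrm{ord}_p\gamma\bmod 2,\qquad z_p(\gamma)=(\gamma,d)_p,$$
which we call $x_a,z_a$ when $p=p_a$. For $J\subset[t]$, let $H_J\subset\mathcal S(\chi)$ be defined by $z_p=0$ for all $p\in D'$ other than the $p_a$ with $a\in J$. By reciprocity, $H_\emptyset\simeq\overline H(\chi)$. Localization gives a map
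$$H_J\longrightarrow V/2V\oplus(\F^2)^J .$$
The \textbf{state at $J$} is the pair $(\overline W,\kappa)$ consisting of its image, which is Lagrangian by Poitou--Tate duality, and the dimension of its kernel. Put $m=n+|J|$. Let $\nu_m$ be the law under which $\overline W$ is uniform and independent of $\kappa$, and
$$\Prob(\kappa)=\prod_{i>m}(1+2^{-i})^{-1}\cdot2^{-m\kappa}\prod_{i=1}^\kappa(2^i-1)^{-1}.$$
These numbers sum to $1$ by an identity of Euler.

Let $\kappa_0$ be the dimension of the space of $\gamma\in\mathcal S(\chi_0)$ that vanish in $V/2V$ and satisfy $(\gamma,d)_p=0$ for $p\in D_0\setminus\{p_0\}$. It is constant on cells.

\begin{proposition}\label{markov}
\emph{(i)} The quantity $\limsup_X\Prob(\kappa_0>r)$ tends to $0$ as $r\to\infty$, uniformly in $t$.

\emph{(ii)} For $J$ of fixed size, the total variation distance between $\nu_m$ and the law of the state at $J$ tends to $0$ as $X\to\infty$ and then $t\to\infty$.
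\end{proposition}

\begin{proof}
The number $\kappa_0$ depends only on $\chi_0$ and the vector $(\sum_ae_{ap})_{p\in D_0}$, which is asymptotically uniform. So its law changes by $o(1)$ if we use $p_1$ alone. In that case $\kappa_0\le1+\dim\ker(\overline H(\chi)\to V/2V)$, and (i) follows from Lemma \ref{sample} and Theorem \ref{smith}.

For (ii) we use a Markov chain, in the spirit of \cite{SD} and \cite{KMR}. We may take all the symbols to be exactly uniform. By Lemma \ref{typical}, a $\Sigma$-unit that is a square at all primes of $D_0\setminus\{p_0\}$ is a square. Hence $\mathcal S(\chi)$ embeds, as a Lagrangian, in the sum of $V/2V$ and the $(x,z)$-space, and an element with $x=z=0$ is trivial. This Lagrangian is obtained from that of $\chi_0$ in two steps. First adjoin free coordinates $x_a$, with $z_a=0$. Then replace $z$ by $z+Tx$, where $T$ is the symmetric form
$$\sum_{a}\sum_{p\in D_0}e_{ap}(x_a+x_p)^{\otimes2}+\sum_{a<b}e_{ab}(x_a+x_b)^{\otimes2},\qquad x_{p_0}=0 .$$
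So $T$ is uniform among the symmetric matrices whose block on $D_0\setminus\{p_0\}$ is diagonal with entries $T_{pp}=\sum_aT_{ap}$.

Let $X_1$ be the subspace on which the $x_a$ with $a\notin J$ are all equal. Every symmetric form vanishing on $X_1\times X_1$ has the shape just described. So, given its restriction to $X_1$, the form $T$ is a uniform symmetric extension. After a change of basis in the coordinates outside $J$, our system thus arises from the system on $X_1$ by adding $t-|J|-1$ coordinates one at a time, each with an independent uniform row of $T$. The state of the system on $X_1$ has $\kappa\le\kappa_0+1$.

We compute the effect of adding one coordinate $(x_*,z_*)$. Let $H$ be the current solution space, with state $(\overline W,\kappa)$. As $x$ is injective on $H$, the new row makes $z_*$ a uniform functional $f$ on $H$. Before we impose $z_*=0$, the solutions have Lagrangian image in the target space enlarged by the $(x_*,z_*)$-plane. There are three cases.
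\begin{itemize}
\item If $f$ is nonzero on the kernel of $H\to\overline W$, isotropy forces $x_*=0$. The new state is $(\overline W,\kappa-1)$.
\end{itemize}
Otherwise $f$ is a functional on $\overline W$ and there is a solution with $x_*=1$. Its $z_*$ is a fair bit, because of the diagonal entry of the new row. Its image $w$ in the target satisfies $\langle w,\cdot\rangle=f$ on $\overline W$.
\begin{itemize}
\item If $f=0$, then $w\in\overline W$. The new state is $(\overline W,\kappa)$ or $(\overline W,\kappa+1)$, with equal probability.
\item If $f\ne0$, then $\kappa$ is unchanged, and $\overline W$ is replaced by one of the two other Lagrangians containing $\ker f$, with equal probability.
\end{itemize}
So $\kappa$ drops with probability $1-2^{-\kappa}$, and each of the other outcomes has probability $2^{-\kappa-m-1}$. This chain is irreducible, aperiodic, and reversible with respect to $\nu_m$. Its initial state is tight by (i), so its law converges to $\nu_m$.
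\end{proof}

\section{Proof of Main Theorem}\label{pf}

We begin by expressing $W_\chi$ through a graded matrix. The entries are Fox derivatives, as in the analogy between primes and links \cite{Mo}.

Choose symplectic coordinates $(\alpha,\beta):V\simeq R^n\oplus R^n$. Call $\chi$ \textbf{transverse} if $\alpha\circ\loc$ is injective on $H(\chi)$, or equivalently on $\overline H(\chi)$. In that case Lemma \ref{lag} shows that $\alpha\circ\loc$ is bijective, and that $W_\chi$ is the graph $\beta=Y_\chi\alpha$ of a symmetric matrix $Y_\chi$.

\begin{proposition}\label{matrix}
On each cell there is a graded matrix $\MM$, with at most $n+\kappa_0$ fixed indices, such that $M$ is invertible exactly when $\chi$ is transverse, and then $Y=Y_\chi$. Moreover, for any $J\subset[t]$, $M$ is invertible exactly when the state at $J$ has $\kappa=0$ and is the graph of a map $(\alpha,z_J)\mapsto(\beta,x_J)$. The matrix of that map is
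\begin{equation}\label{graph}
\begin{pmatrix}Y&U'_{\bullet J}\\U_{J\bullet}&G_{JJ}\end{pmatrix}\bmod2.
\end{equation}
\end{proposition}

\begin{proof}
Let $P=\bigcup P_a$, and let $\mathcal G$ be the Galois group of the maximal pro-2 extension of $K$ unramified outside $\Sigma\cup D_0\cup P$. For $p\in D_0\cup P$, choose a generator $\iota_p$ of tame inertia and a Frobenius $\varphi_p$ in the same decomposition group, with $\pi_p(\varphi_p)=0$ when $p\in P$. Choose $g_1,\dots,g_h$, with $h=r_2+|\Sigma|$, that lift a basis of $\Gal(K_\Sigma/K)$ and satisfy $\pi_p(g_i)=0$ for $p\in P$. The $g_i$ and $\iota_p$ form a basis of the Frattini quotient of $\mathcal G$, so they generate $\mathcal G$.

An element of $H(\chi)$ has a unique representative $c$ with $c(\iota_{p_0})=0$. It factors through $\mathcal G$ and vanishes on $\iota_p$ for $p\notin D$. So it is determined by the $h+|D'|$ unknowns $c(g_i)$ and $c(\iota_p)$, $p\in D'$. It satisfies the following linear equations.
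\begin{enumerate}
\item[(a)] For $p\in D'$, the equation $c(\varphi_p)-\varepsilon(\varphi_p)c(\iota_p)=0$.
\item[(b)] For $v\in\Sigma$ with $\chi_v\neq1$, one equation expressing $c\in Z_v$.
\item[(c)] The $n$ equations prescribing $\alpha(\loc\,c)$.
\end{enumerate}
To make (b) and (c) precise, evaluate at $m_v+2$ generators of the maximal pro-2 quotient of $G_{K_v}$. This embeds the free module $Z_v$ as a summand of $R^{m_v+2}$, of corank one when $\chi_v\ne1$. So (b), (c) and the coordinates of $\beta(\loc\,c)$ are given by constant linear combinations of values of $c$ at fixed elements of $\mathcal G$.

By (\ref{rank}), the system is square. Write it as $Mc+B\alpha=0$, write $\beta=B'c$, and put $B''=0$. The index $a\in[t]$ labels the unknown $c(\iota_{p_a})$ and equation (a) at $p_a$. The other indices of $M$ are fixed.

Modulo $2$, every assignment of the unknowns defines a homomorphism $\gamma$ on $\mathcal G$. Equations (b) say that $\gamma\in\mathcal S(\chi)$, and the left side of (a) is $z_p(\gamma)$. This proves the criteria for invertibility and formula (\ref{graph}). If $\chi$ is transverse, every $\alpha$ comes from an element of $H(\chi)$, which must be the unique solution of the system. Hence $Y=Y_\chi$.

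We check that $\MM$ is graded. All the pairs $(c,\chi)$ that occur factor through one finite quotient of $\mathcal G$. In that quotient, write each element $g$ once and for all as a product $s_1\cdots s_l$ of generators. Then
$$c(g)=\sum_j\chi(s_1\cdots s_{j-1})\,c(s_j),$$
and we use these expressions to define the entries of $\MM$. The coefficient of an unknown is thus a sum of values $\chi(\tau)$, over a list of elements $\tau$ that depends only on $g$ and the generator in question. With $\pi_p(\tau)\in\{0,1\}$, we have
$$\chi(\tau)=\chi_0(\tau)\prod_{a\in[t]}\big(1-2\pi_{p_a}(\tau)\big).$$
Expanding the factors with $a\notin\{r,c\}$ gives the form (\ref{expansion}). The remaining term $\varepsilon(\varphi_p)$ is constant on the cell for $p\in D_0$. For $p=p_a$ it is the parity of $\sum_{q\in D_0}e_{aq}+\sum_be_{ab}$. This proves (G2).

Modulo $2$, the coefficient of an unknown in $c(g)$ is the value at $g$ of the corresponding element of the dual basis. The element dual to $g_i$ is a $\Sigma$-unit. The element dual to $\iota_p$ is $\pi_p$ for $p\in P$, and is $\pi_p$ times a $\Sigma$-unit for $p\in D_0$. The primes of $P$ split in $K_\Sigma$, and their $\pi_p$ are squares at $\Sigma$. This gives (G1).

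Finally we reduce the size. The fixed block of $M$ is constant modulo $2$, with corank at most $n+\kappa_0$. Take a maximal submatrix of it that is invertible modulo $2$, and replace $\MM$ by the Schur complement with respect to this submatrix. This does not affect the invertibility of $M$, the matrix $Y$, or the entries in (\ref{graph}), and it preserves (G1). The functions $\sum_I2^{|I|}f_I(p_I)$ form a ring whose elements are constant modulo $2$, so the inverse of the submatrix has entries in this ring. Multiplying out shows that (G2) is preserved as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equi}]
The first claim is Proposition \ref{markov} with $J=\emptyset$.

For the second, rename the given set $\Sigma_0$, let $2n_0$ be the rank of its module, and choose symplectic coordinates on that module. We claim that for every nontrivial character $\psi$ of the symmetric $n_0\times n_0$ matrices,
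\begin{equation}\label{goal}
\E\,[1_{\rm transverse}\ \psi(Y_\chi)]\longrightarrow0 .
\end{equation}
This implies that the Lagrangians transverse to $\ker\alpha$ are asymptotically equally likely. Any two Lagrangians have a common Lagrangian complement: this can be checked modulo $2$, where it reduces to the case of a plane, which has three lines. So (\ref{goal}) proves the theorem.

Fix $\eta>0$ and take $N$ from Proposition \ref{cancel}. Choose $\Sigma\supset\Sigma_0$ so large that all but a proportion $\eta$ of the characters are trivial at $N$ or more places of $\Sigma\setminus\Sigma_0$. We treat separately each choice of local components at $\Sigma$ with this property, so that $n\ge n_0+N$. At each new place with $\chi_v=1$, choose the coordinate $\alpha$ on $V_v$ to vanish on the unramified line. At the other new places $V_v=0$. Transversality is then the same condition for $\Sigma$ and for $\Sigma_0$, and the matrix for $\Sigma_0$ is the block $Y^\flat$ of the matrix for $\Sigma$.

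Apply Section \ref{modtwo} to $\Sigma$. Take $b$ disjoint blocks in $[t]$. Let $\mathbf g_1,\dots,\mathbf g_b$ be the indicators that they are good, and let $\mathbf t$ be the indicator of transversality. Let $J$ be one block or the union of two. By Propositions \ref{markov} and \ref{matrix}, given transversality, the matrix (\ref{graph}) is asymptotically a uniform symmetric matrix. The goodness of a block prescribes some of its entries, and different blocks involve different entries. So there is a $q>0$, depending only on $n$ and $N$, with
$$\E\,\mathbf g_i=q\,\E\,\mathbf t+o(1),\qquad\E\,\mathbf g_i\mathbf g_j=q^2\,\E\,\mathbf t+o(1)\quad(i\ne j),$$
as $X\to\infty$ and then $t\to\infty$. Consequently
$$\E\Big(\mathbf t-\frac1{bq}\sum_i\mathbf g_i\Big)^2\le\frac1{bq}+o(1).$$
Fix $b$, and then $t$, such that for large $X$ this is at most $\eta^2$ and every $\E\,\mathbf g_i$ is at most $2q$.

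On the cells with $\kappa_0\le r$, the matrices of Proposition \ref{matrix} have finitely many shapes. Proposition \ref{cancel} applies to every sequence of such cells, and hence uniformly to all of them. By Proposition \ref{markov}(i), the other cells are negligible as $r\to\infty$. Therefore $\limsup_X|\E[\mathbf g_i\,\psi(Y^\flat)]|\le2q\eta$, and so
$$\limsup_X\big|\E[\mathbf t\,\psi(Y^\flat)]\big|\le3\eta .$$
Summing over the local components at $\Sigma$ bounds the limit superior of the absolute value in (\ref{goal}) by $4\eta$. As $\eta$ is arbitrary, (\ref{goal}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $|\mathcal F(X)|\sim cX$ with $c$ independent of the local components, the $\chi_v$ are distributed as in the introduction. By Theorem \ref{equi} and Proposition \ref{selmer}, the upper and lower densities of the $\chi$ with $S_k(A^\chi)\simeq B$ both lie within $\E\,2^{-n}$ of the probability given by the model for $\Sigma$. By (\ref{rank}), $\E\,2^{-n}\to0$ as $\Sigma$ grows. So the density and the limit exist and are equal.

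Now suppose that $S_k(A^{\chi_1})\simeq B$ with $\chi_1\ne1$. For each nonzero $\gamma\in\overline H(\chi_1)$, the Chebotarev theorem gives a prime outside $\Sigma$ at which $\chi_1$ is trivial and $\gamma$ is not. Adding these primes to $\Sigma$ makes $\loc$ injective for $\chi_1$. By Theorem \ref{equi}, a positive density of characters $\chi$ agree with $\chi_1$ at $\Sigma$, have injective $\loc$, and satisfy $W_\chi=W_{\chi_1}$. All of them have $S_k(A^\chi)\simeq B$.

Both arguments are unchanged if finitely many $\chi_v$ are prescribed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tate}]
Let $C$ be the common subgroup, and write $E[2^k]=C\oplus C'$. At $v\mid2$ the reduction is split, because $E[4]$ is rational. So $E^\chi$ is uniformized by the torus $\mathbb G_m^\chi$, whose $H^1$ is killed by $2$. A class in $H^1(K_v,\mu_{2^k}(\chi))$ that lifts to $\mu_{2^{k+1}}(\chi)$ therefore dies in $H^1(K_v,E^\chi)$. Hence $L_v\supset V_v\otimes C$, and comparing orders gives equality.

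Let $I\subset V$ be the sum of the unramified lines at the odd places of $\Sigma$ with $\chi_v=1$. These are places of good reduction, and $I$ has rank $n-u$. We have shown that $L=(I^\perp\otimes C)\oplus(I\otimes C')$, so
$$L\cap(W\otimes E[2^k])\simeq(W\cap I^\perp)\oplus(W\cap I).$$
The map $I\to V/W$ has kernel $W\cap I$, and its cokernel is dual to $W\cap I^\perp$. Diagonalizing it gives $W\cap I^\perp\simeq R^u\oplus(W\cap I)$. Now apply Theorem \ref{main} and Lemma \ref{lambda}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Let $F$ correspond to $\chi$. We have $(1-\sigma)\Cl(F)\simeq\Cl(F)/\Cl(F)^\sigma$. The quotient of $\Cl(F)^\sigma$ by the classes of invariant ideals is $(\mathcal O_K^\times\cap N_{F/K}F^\times)/N_{F/K}\mathcal O_F^\times$. A unit that is a norm is a square at every prime of $D$, and for a set of $\chi$ of density one this forces it to be a square in $K$. We may therefore replace $(1-\sigma)\Cl(F)$ by the quotient $\Cl^*$ of $\Cl(F)$ by the classes of invariant ideals.

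The exact sequence $0\to R(\chi)\to\mathrm{Ind}_F^KR\to R\to0$ identifies the cocycles for $R(\chi)$, modulo $R\varepsilon$, with the characters $f:G_F\to R$ of trivial corestriction. By class field theory, these are the characters that vanish on the ideles of $K$. Such an $f$ factors through $\Cl^*$ exactly when it is unramified above the split places and trivial on the decomposition groups above the nonsplit places. The latter condition says that the cocycle lies locally in $R\varepsilon$.

Thus $\mathrm{Hom}(\Cl^*,R)\simeq\loc^{-1}(I)$, where $I$ is the sum of the unramified lines at the $v\in\Sigma$ with $\chi_v=1$. This is a free isotropic submodule of rank $n-r_2$. The result follows from Theorem \ref{equi} and Lemma \ref{lambda} on letting $\Sigma$ grow.
\end{proof}

\end{document}
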